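\documentclass[oneside,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\MM}{\mathbb{M}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\pr}{pr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}

\begin{document}

\title[Linear Moufang sets and 5-graded Lie rings]{Linear Moufang sets, 5-graded Lie rings,\\ and the root groups conjecture}
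\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20E42, 20B22, 20G15, 17B60, 17B70}
\keywords{Moufang set, split BN-pair, linear group, 5-graded Lie algebra, structurable algebra, Ree group}

\begin{abstract}
We classify the infinite proper Moufang sets with nilpotent root groups whose little projective group is linear over a field of characteristic $\neq 2$. They are the Moufang sets of simple algebraic groups of relative rank one and the Ree--Tits Moufang sets. The proof recovers a simple 5-graded Lie algebra and its grading torus from the abstract group. We also construct a linear proper Moufang set with non-abelian free root groups. This disproves the conjecture that the root groups of a proper Moufang set are nilpotent.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Moufang set is a set $X$, $|X|\ge 3$, with a family of permutation groups $U_x$, $x\in X$, called root groups, such that $U_x$ fixes $x$, acts simply transitively on $X\setminus\{x\}$, and $gU_xg^{-1}=U_{gx}$ for all $g$ in the little projective group $\Gamma=\langle U_x\mid x\in X\rangle$. It is called proper if $\Gamma$ is not sharply 2-transitive. J.~Tits~\cite{T92} introduced this notion as the rank one case of a Moufang building. Moufang sets with nilpotent root groups correspond to split BN-pairs of rank one. The basic examples come from simple algebraic groups of relative rank one.

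The finite proper Moufang sets were determined by E.~Shult~\cite{Sh} and by C.~Hering, W.~Kantor and G.~Seitz~\cite{HKS}. Irreducible spherical Moufang buildings of rank $\ge 2$ are classified without any finiteness assumption~\cite{TW}. For infinite proper Moufang sets the classification is a long-standing problem, and the expectation has been that all of them are of algebraic origin. Two conjectures make parts of this expectation precise. The root groups conjecture, see~\cite{Se,DST}, states that the root groups of a proper Moufang set are nilpotent, and that they are abelian if and only if the Moufang set is special. Y.~Segev~\cite{Se} proved that abelian implies special. The second conjecture, which goes back to~\cite{DW,DS}, states that proper Moufang sets with abelian root groups come from Jordan division algebras.

We call a Moufang set \emph{linear over a field $K$} if the abstract group $\Gamma$ embeds into $\GL_n(K)$ for some $n$. No compatibility between this embedding and the action on $X$ is required. Our first result extends the theorem of Shult and Hering--Kantor--Seitz to infinite linear groups with a split BN-pair of rank one.

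\begin{theorem}\label{thm:1}
Let $\MM$ be an infinite proper Moufang set which is linear over a field $K$ of characteristic $\neq 2$. The following conditions are equivalent.
\begin{enumerate}
\item The root groups of $\MM$ are nilpotent.
\item $\MM$ is the Moufang set of an absolutely simple algebraic group of $k$-rank $1$ over a field $k$ with $\Char k=\Char K$, or $\Char K=3$ and $\MM$ is a Ree--Tits Moufang set.
\end{enumerate}
If $\Char K\neq 3$, they are also equivalent to the following one.
\begin{enumerate}
\item[(3)] $\MM$ is the Moufang set of a finite-dimensional central structurable division algebra over a field $k$ with $\Char k=\Char K$.
\end{enumerate}
\end{theorem}

All Moufang sets in (2) are linear. The substance of the theorem is the implication $\mathit{(1)\implies(2)}$. It is prepared in \S~\ref{sec:grading}, and follows from Theorem~\ref{thm:alg} of \S~\ref{sec:lie} and Theorem~\ref{thm:ree} of \S~\ref{sec:ree}.

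The closest earlier results known to us assume more about the group, the representation, or the root groups. G.~Prasad~\cite{Pr} showed that weakly split spherical Tits systems are standard in a group which is already known to be the group of rational points of a quasi-reductive group. F.~Timmesfeld~\cite{Tim} and M.~Gr\"uninger~\cite{G22} studied rank one groups that have a quadratic or a cubic module. Gr\"uninger~\cite{G24} proved the Jordan algebra conjecture under a finite-dimensionality assumption on the abelian root groups. P.-E.~Caprace and T.~De Medts~\cite{CD} treated boundaries of locally finite trees with torsion-free root groups.

Our approach comes from the paper of A.~Stavrova~\cite{St}, who showed that in characteristic $\neq 2,3$ a non-trivial 5-grading forces a finite-dimensional central simple Lie algebra to be of Chevalley type. We borrow the principle that an isotropic group should be recognized through a 5-grading. We also borrow two tools used there: the grading torus, and the expression of the grading derivation as a bracket of two homogeneous elements. In our setting there is at first neither a grading nor a ground field. We show that the Moufang condition forces a 5-grading on the Lie algebra of the Zariski closure of $\Gamma$, and that the $\mu$-maps produce points of the grading torus inside $\Gamma$. The conjugates of the top component of a root group then span a simple Lie ring, whose centroid is the field $k$. Since this Lie ring sits inside a known Lie algebra, we do not need the classification of modular simple Lie algebras on which~\cite{St} relies. The idea of reading off a field from the centre of a unipotent subgroup, in particular for Ree groups, appears for finite groups in the work of M.~Larsen and R.~Pink~\cite{LP}.

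Our second result shows that condition (1) is not automatic.

\begin{theorem}\label{thm:2}
There is a countable proper Moufang set whose little projective group and root groups are non-abelian free groups. In particular, the nilpotency assertion of the root groups conjecture is false, even for linear Moufang sets.
\end{theorem}

The construction is given in \S~\ref{sec:free}. It adapts the method of partial actions by which K.~Tent and M.~Ziegler~\cite{TZ} obtained non-split sharply 2-transitive groups, first found in~\cite{RST}. In contrast, the other open assertion of the root groups conjecture is true for linear groups.

\begin{corollary}\label{cor:special}
Let $\MM$ be an infinite special proper Moufang set which is linear over a field $K$. Then its root groups are abelian. If $\Char K\neq 2,3$, then $\MM$ is the Moufang set of a finite-dimensional Jordan division algebra.
\end{corollary}

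The last statement is close to the main result of~\cite{G24}. We do not classify the linear Moufang sets in characteristic $2$, where Suzuki groups and groups of mixed type occur. The case of non-linear Moufang sets with nilpotent root groups also remains open.

Algebraic groups over an algebraically closed field are identified with their groups of points, and topological terms refer to the Zariski topology. Standard facts on reductive groups and their parabolic subgroups can be found in~\cite{Bo}.

\section{Preliminaries on Moufang sets}

\begin{notation}
Let $\MM=(X,(U_x))$ be a Moufang set. We fix two points $\infty,0\in X$ and an element $w\in\Gamma$ that interchanges them. We write $U=U_\infty$ and $U^-=U_0$. We denote by $B$ the stabilizer of $\infty$ in $\Gamma$, and by $H$ the stabilizer of both points. Thus $\MM$ is proper if and only if $H\neq 1$. Considering the image of $\infty$ under an element of $\Gamma$, one obtains
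\begin{equation}\label{eq:bruhat}
B=U\rtimes H,\qquad \Gamma=B\sqcup UwB=U^-HU\sqcup wB.
\end{equation}
For $1\neq u\in U$ the double coset $U^-uU^-$ contains a unique element $\mu(u)$ that interchanges $\infty$ and $0$.
\end{notation}

\begin{definition}
Identify $U$ with $X\setminus\{\infty\}$ by $u\mapsto u0$. The Moufang set is \emph{special} if the maps $\mu(u)$ commute with inversion on $U\setminus\{1\}$.
\end{definition}

\begin{lemma}\label{lem:normal}
Let $\Delta\neq 1$ be a normal subgroup of $\Gamma$. Then $\Gamma=\Delta U$. If $\MM$ is proper, then $\Delta$ is not solvable.
\end{lemma}
\begin{proof}
Since $\Gamma$ is 2-transitive, $\Delta$ is transitive. Hence $\Delta U$ contains all root groups and equals $\Gamma$. If $\Delta$ is solvable, replace it by the last non-trivial term of its derived series. Then $\Delta$ is abelian and transitive, so $\Delta\cap B=1$. This gives $B=U$ and $H=1$.
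\end{proof}

\begin{definition}
Let $\GG$ be an absolutely simple algebraic group of $k$-rank $1$ over a field $k$. The points of the \emph{Moufang set of $\GG$} are the proper parabolic $k$-subgroups $P$, and the root group at $P$ is $R_u(P)(k)$.
\end{definition}

\begin{definition}\label{def:ree}
Let $G$ be the split group of type $G_2$ over $\FF_3$, with opposite Borel subgroups $P,P^-$ and their unipotent radicals $R,R^-$. Let $a$ be the short and $b$ the long simple root. Let $\alpha\mapsto\bar\alpha$ be the involution of the root system that commutes with $-1$ and interchanges
\[
a\leftrightarrow b,\qquad a+b\leftrightarrow 3a+b,\qquad 2a+b\leftrightarrow 3a+2b.
\]
For suitable parametrizations $x_\alpha$ of the root subgroups, there is an isogeny $\pi:G\to G$ that sends $x_\alpha(t)$ to $x_{\bar\alpha}(t)$ if $\alpha$ is long, and to $x_{\bar\alpha}(t^3)$ if $\alpha$ is short; see~\cite[\S~12.4]{Ca}. Its square is the Frobenius endomorphism.

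Let $k$ be a field of characteristic $3$ with an endomorphism $\theta$ such that $\theta^2(t)=t^3$. Put $R^\theta=\{r\in R(k)\mid \pi(r)=\theta(r)\}$, and define $(R^-)^\theta$ similarly. The \emph{Ree--Tits Moufang set} of $(k,\theta)$ is the orbit of $P$ under $\langle R^\theta,(R^-)^\theta\rangle$, with the conjugates of $R^\theta$ as root groups~\cite{T61}.
\end{definition}

\section{The 5-grading attached to a linear Moufang set}\label{sec:grading}

Until the end of the proof of Theorem~\ref{thm:ree}, $\MM$ is an infinite proper Moufang set with nilpotent root groups which is linear over an algebraically closed field $K$ of characteristic $\neq 2$. We first replace the given representation by one that reflects the action on $X$.

\begin{theorem}\label{thm:embed}
The group $\Gamma$ is a dense subgroup of an adjoint simple algebraic group $G$ over $K$ having proper parabolic subgroups $P_x$, $x\in X$, with the following properties.
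\begin{enumerate}
\item $\gamma P_x\gamma^{-1}=P_{\gamma x}$ for all $\gamma\in\Gamma$.
\item $P_x$ and $P_y$ are opposite whenever $x\neq y$.
\item $U$ is a dense subgroup of $R_u(P_\infty)$, and $B$ is a dense subgroup of $P_\infty$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\overline\Gamma$ be the closure of $\Gamma$ in $\GL_n(K)$, and let $G$ be the adjoint group of the quotient of $\overline\Gamma{}^\circ$ by its radical. Since $\Gamma$ is infinite, the normal subgroup $\Gamma\cap\overline\Gamma{}^\circ$ is non-trivial. By Lemma~\ref{lem:normal} it is not solvable, so $G\neq 1$. Conjugation defines a homomorphism $\Gamma\to\Aut(G)$ whose image contains a dense subgroup of $G=\Aut(G)^\circ$. It is injective, because every proper quotient of $\Gamma$ is nilpotent by Lemma~\ref{lem:normal}. From now on closures are taken in $\Aut(G)$.

The group $V=\overline U{}^\circ$ is non-trivial, connected, nilpotent, and normal in $\overline B$. By~\eqref{eq:bruhat}, $\Gamma$ is covered by finitely many double cosets $Vg\overline B{}^\circ$. Hence there is $g_0\in G$ such that
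\begin{equation}\label{eq:dense}
Vg_0\overline B{}^\circ\ \text{ is dense in }G.
\end{equation}

We claim that $V$ is unipotent. Its unique maximal torus $D$ is normalized, and hence centralized, by $\overline B{}^\circ\supseteq V$. Fix $t\in D$ and a faithful representation of $G$. The characteristic polynomial of $tgt^{-1}g^{-1}$ depends only on the double coset $C_G(D)gC_G(D)$. By~\eqref{eq:dense} it does not depend on $g\in G$, so $tgt^{-1}g^{-1}$ is always unipotent. If $g$ normalizes a maximal torus containing $D$, this commutator is also semisimple, and hence trivial. Thus the Weyl group fixes $D$ pointwise. As $G$ is semisimple, $D=1$.

By the Borel--Tits theorem~\cite[\S\S~2--3]{BT}, there is a parabolic subgroup $P$ of $G$ such that $V\subseteq R=R_u(P)$ and $P$ is stable under all automorphisms of $G$ that stabilize $V$. In particular, $P\neq G$, the group $B$ normalizes $P$, and $\overline B{}^\circ\subseteq P$. Since $\dim R+\dim P=\dim G$, it follows from~\eqref{eq:dense} that $V=R$, that $\overline B{}^\circ=P$, and that $R\cap g_0Pg_0^{-1}$ is finite. Comparing roots with respect to a common maximal torus of $P$ and $g_0Pg_0^{-1}$, we see that these two subgroups are opposite.

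Put $P_{\gamma\infty}=\gamma P\gamma^{-1}$ for $\gamma\in\Gamma$. The elements $g\in G$ such that $gPg^{-1}$ is opposite to $P$ form a non-empty open set, which meets $\Gamma$. So (2) holds for one pair of distinct points. By 2-transitivity it holds for all pairs.

Next we show that $U\subseteq R$. Put $L=P\cap P_0$ and let $u\in U$. As $R$ is transitive on the parabolic subgroups opposite to $P$, there is $r\in R$ such that $c=ru\in\overline U$ normalizes both $P$ and $P_0$. The finite normal subgroup $\overline U/R$ of $\overline B/R$ is centralized by the connected group $P/R$. Hence $[c,L]\subseteq R\cap L=1$. An automorphism of $G$ that fixes a maximal torus $T\subseteq L$ pointwise belongs to $T$, so $c\in T$. If $\alpha(c)\neq 1$ for a root $\alpha$ of $R$, then commutation with $c$ maps the root subgroup of $\alpha$ onto itself. This contradicts the nilpotency of $\overline U$. Thus all roots are trivial on $c$, so $c=1$ and $u\in R$.

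It follows that $\Gamma\subseteq G$ and $B\subseteq P$. Finally, project $G$ onto a simple factor in which the image of $P$ is proper. The projection is injective on $\Gamma$ by Lemma~\ref{lem:normal}, and it preserves (1)--(3).
\end{proof}

\begin{notation}
We write $P=P_\infty$, $P^-=P_0$ and $L=P\cap P^-$, so that $H\subseteq L$. The unipotent radicals of $P$ and $P^-$ are $R$ and $R^-$. We fix a maximal torus $T\subseteq L$. The elements of $G$ that interchange $P$ and $P^-$ form the coset $N=wL$.
\end{notation}

\begin{lemma}\label{lem:mu}
Let $1\neq u\in U$.
\begin{enumerate}
\item If $u\in P^-nP^-$ and $n$ normalizes $T$, then $n\in N$.
\item If $u=yny'$ with $y,y'\in R^-$ and $n\in N$, then $n=\mu(u)$ and $y,y'\in U^-$.
\item If $l\in L$ and $lul^{-1}\in U$, then $\mu(lul^{-1})=l\mu(u)l^{-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $u0\neq 0$, the subgroup $uP^-u^{-1}$ is opposite to $P^-$. In (1) the same then holds for $nP^-n^{-1}$. This subgroup contains $T$, so it equals $P$, and consequently $nPn^{-1}=P^-$.

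The product map $R^-\times N\times R^-\to G$ is injective, being a translate of the product map $R\times L\times R^-\to G$. Since $u\in U^-\mu(u)U^-$ and $\mu(u)\in N$, this gives (2). Claim (3) follows from (2).
\end{proof}

Choose simple roots with respect to $T$ for which $P$ is standard. Let $\ell$ be the cocharacter of $T$ that takes the value $0$ on the simple roots of $L$ and $1$ on the other simple roots. We call $\langle\alpha,\ell\rangle$ the \emph{level} of a root $\alpha$. The cocharacter $\ell$ is central in $L$ and depends only on the pair $(P,L)$. The pair $(P^-,L)$ gives $-\ell$, so every element of $N$ inverts $\ell$.

Let $d$ be the highest level, and let $Z$ and $Z^-$ be the products of the root subgroups of level $d$ and $-d$. These groups are commutative. We identify them with their Lie algebras by means of $\exp(\sum c_\alpha e_\alpha)=\prod x_\alpha(c_\alpha)$. The operators $\ad e_\alpha$ of level $d$ commute, and all terms of degree $\ge 3$ in the expansion of $\Ad\prod x_\alpha(c_\alpha)$ vanish, since they raise the level by more than $2d$. The same holds for level $-d$. Therefore
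\begin{equation}\label{eq:exp}
\Ad(\exp z)=1+\ad z+\tfrac12(\ad z)^2\qquad\text{for }z\in\Lie(Z)\cup\Lie(Z^-).
\end{equation}
As $\Ad$ is faithful, $\exp$ is equivariant for $L$ and $N$. We put
\[
S=\{z\in\Lie(Z)\mid \exp z\in U\},\qquad S^-=\{z\in\Lie(Z^-)\mid \exp z\in U^-\}.
\]
These are $H$-invariant additive groups, and $S^-=\Ad(w)S$. We abbreviate $\mu(\exp z)$ to $\mu(z)$.

\begin{lemma}\label{lem:S}
If $(G,\Char K)\neq(G_2,3)$, then $S\neq 0$.
\end{lemma}
\begin{proof}
Under our assumptions the structure constants of $G$ are non-zero in $K$, and the $i$-th term of the lower central series of $R$ is the product of the root subgroups of level $\ge i$~\cite[Lemma 4]{ABS}. Since $U$ is dense in $R$, the $d$-th term for $U$ is a non-trivial subgroup of $Z$.
\end{proof}

\begin{theorem}\label{thm:grading}
Assume that $S\neq 0$. Then $d\le 2$, so the cocharacter $\lambda=(2/d)\ell$ defines a $5$-grading $\g=\Lie(G)=\bigoplus_{i=-2}^2\g_i$ with $\g_2=\Lie(Z)$. Let $\zeta\in\g_0$ be the image of $1$ under the differential of $\lambda$, so that $\ad\zeta$ is the grading derivation. For every $0\neq z\in S$ the following hold.
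\begin{enumerate}
\item The map $(\ad z)^2:\g_{-2}\to\g_2$ is bijective.
\item There is $y\in S^-$ such that $[z,y]=\zeta$.
\item If $t\in K^\times$ and $tz\in S$, then $\lambda(t)\in H$.
\end{enumerate}
\end{theorem}
\begin{proof}
The roots of level divisible by $d$ form a closed subsystem. It is the root system of the reductive group $M=\langle L,Z,Z^-\rangle$, in which $Z^-L$ is a parabolic subgroup. By the Bruhat decomposition of $M$ we have $\exp z\in Z^-LnLZ^-$ for some $n\in M$ normalizing $T$. Lemma~\ref{lem:mu} shows that $n\in N$ and that
\begin{equation}\label{eq:z}
\exp z=\exp(y)\,\mu(z)\exp(y')\qquad\text{with }y,y'\in S^-.
\end{equation}
The reflection in a root $\alpha$ of $M$ changes $\ell$ by $\langle\alpha,\ell\rangle\alpha^\vee$. Hence the Weyl group of $M$ fixes $\ell$ modulo $dX_*(T)$. As $n$ inverts $\ell$, we obtain $2\ell\in dX_*(T)$. Pairing with a root of level $1$ shows that $d$ divides $2$.

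(1) Let $\pr_i$ be the projection onto $\g_i$. The group $R^-$ fixes $\g_{-2}$ pointwise and does not change the $\g_2$-component of any vector. So~\eqref{eq:exp} and~\eqref{eq:z} give
\[
\tfrac12(\ad z)^2v=\pr_2(\Ad(\exp z)v)=\Ad(\mu(z))v\qquad\text{for }v\in\g_{-2}.
\]

(2) Apply both sides of $\exp(-y)\exp z=\mu(z)\exp y'$ to $\zeta$. This yields
\[
\zeta-2y-2z+2[y,z]-(\ad y)^2z=-\zeta+2\Ad(\mu(z))y'.
\]
The components of degree $0$ give $[z,y]=\zeta$.

(3) Choose $s\in K$ with $s^2=t$. Then $tz=\Ad(\lambda(s))z$, and Lemma~\ref{lem:mu} gives $\mu(tz)=\lambda(s)\mu(z)\lambda(s)^{-1}=\lambda(t)\mu(z)$. Hence $\lambda(t)=\mu(tz)\mu(z)^{-1}\in H$.
\end{proof}

\section{5-Graded Lie rings and groups of relative rank one}\label{sec:lie}

In this section $(G,\Char K)\neq(G_2,3)$, so Theorem~\ref{thm:grading} applies. Our aim is the following result.

\begin{theorem}\label{thm:alg}
There are a subfield $k\subseteq K$ and a $k$-form $\GG$ of $G$ of $k$-rank $1$ such that $\MM$ is the Moufang set of $\GG$.
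\end{theorem}

Under our assumptions on the characteristic, $\g'=[\g,\g]$ is a simple Lie algebra containing all root spaces~\cite{Ho}. Let $\Lambda\subseteq\g'$ be the additive group generated by the sets $\Ad(\gamma)S$, $\gamma\in\Gamma$.

\begin{lemma}\label{lem:simple}
The group $\Lambda$ is a simple Lie subring of $\g'$ which spans $\g'$ over $K$. Moreover, $\Lambda\cap\g_2=S$ and $\zeta\in\Lambda$.
\end{lemma}
\begin{proof}
Let $z\in S$ and $\gamma\in\Gamma$. If $\gamma\in U^-hU$ with $h\in H$, then $\pr_2(\Ad(\gamma)z)=\Ad(h)z\in S$. If $\gamma\in wB$, then $\Ad(\gamma)z\in\g_{-2}$. By~\eqref{eq:bruhat} we conclude that $\pr_2(\Lambda)=S$, and hence $\Lambda\cap\g_2=S$.

By Theorem~\ref{thm:grading}(3) we have $\lambda(2)\in H$. Thus $S=4S=2S$ and $\Lambda=2\Lambda$. For $z\in S$, formula~\eqref{eq:exp} gives
\[
\ad z=\tfrac12\bigl(\Ad(\exp z)-\Ad(\exp(-z))\bigr),
\]
so $[S,\Lambda]\subseteq\Lambda$. Conjugating by $\Gamma$, we see that $\Lambda$ is a Lie subring. It contains $\zeta$ by Theorem~\ref{thm:grading}(2). Its $K$-span is invariant under $\Gamma$, and hence under $G$. It is therefore a non-zero ideal of $\g'$, and equals $\g'$.

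Let $I\neq 0$ be an ideal of the ring $\Lambda$. Its $K$-span is an ideal of $\g'$, so there is $v\in I$ with $\pr_{-2}(v)\neq 0$. Choose $0\neq z\in S$. By Theorem~\ref{thm:grading}(1), the element $z_1=(\ad z)^2v=(\ad z)^2\pr_{-2}(v)$ is non-zero. It lies in $I\cap\g_2\subseteq S$. Applying Theorem~\ref{thm:grading}(2) to $z_1$, we get $\zeta\in I$. Hence $S=2S=[\zeta,S]\subseteq I$. The same argument applies to each ideal $\Ad(\gamma)^{-1}I$. So $I$ contains all the sets $\Ad(\gamma)S$, and $I=\Lambda$.
\end{proof}

\begin{lemma}\label{lem:form}
There is a subfield $k\subseteq K$ such that $\Lambda$ is a $k$-subspace of $\g'$ and the natural map $\Lambda\otimes_kK\to\g'$ is an isomorphism.
\end{lemma}
\begin{proof}
Let $A\subseteq\End_K(\g')$ be the unital subring generated by $\ad\Lambda$. By Lemma~\ref{lem:simple}, $\Lambda$ is a faithful simple $A$-module. As a ring of matrices, $A$ satisfies a standard identity. Kaplansky's theorem~\cite[Theorem 6.3.1]{He} states that a primitive ring satisfying such an identity is a simple algebra of finite dimension over its centre $k$. The elements of $k$ are $K$-linear and commute with $\ad\g'$, so they are scalars by Schur's lemma. Thus $k$ is a subfield of $K$.

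The ring $\End_A(\Lambda)$ is a division algebra with centre $k$. For $\varphi,\psi$ in this ring we have $\varphi\psi[x,y]=[\varphi x,\psi y]=\psi\varphi[x,y]$. Since $\Lambda=[\Lambda,\Lambda]$, the ring is commutative. Hence it equals $k$, and $A=\End_k(\Lambda)$. Consequently $\Lambda\otimes_kK$ is a simple $A\otimes_kK$-module, and its surjection onto $\g'$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
The homomorphism $G\to\GL(\g')$ is injective on points. The kernel of its differential is $T$-stable. It meets $\Lie(T)$ trivially since $G$ is adjoint, and it contains no root space since $\g'$ is simple. So $G$ is a closed subgroup of $\GL(\g')$. It is the closure of $\Gamma$, which preserves the $k$-structure $\Lambda$. Hence $G=\GG_K$ for a $k$-subgroup $\GG$ of $\GL(\Lambda)$, and $\Gamma\subseteq\GG(k)$. In particular, $k$ is infinite.

Since $S=\Lambda\cap\g_2$ is a $k$-subspace, Theorem~\ref{thm:grading}(3) gives $\lambda(k^\times)\subseteq H$. Therefore $\lambda$ is defined over $k$, and so are $P$, $P^-$, $R$ and $R^-$. Moreover, $\Lambda=\bigoplus_{i=-2}^2\Lambda_i$ with $\Lambda_i=\Lambda\cap\g_i$. Thus $\Lambda$ is a central simple 5-graded Lie algebra over $k$, and $\Gamma$ contains the $k$-points of its grading torus.

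We show that $U=R(k)$. If $z\in\g_2$ and $\exp z\in\GG(k)$, then $2z=\zeta-\Ad(\exp z)\zeta$ lies in $\Lambda$. So $z\in S$, and $Z\cap R(k)\subseteq U$. Consider the map
\[
\phi:R\to\g_1,\qquad \phi(r)=\pr_1(\zeta-\Ad(r)\zeta).
\]
It is an $L$-equivariant surjective homomorphism with kernel $Z$, and $\phi(R(k))\subseteq\Lambda_1$. The subgroup $\phi(U)$ is invariant under $\lambda(k^\times)$, so it is a $k$-subspace of $\Lambda_1$. It is dense in $\g_1=\Lambda_1\otimes_kK$. Hence $\phi(U)=\Lambda_1$, and $U=R(k)$.

By conjugation, $U_x=R_u(P_x)(k)$ for all $x\in X$. This group is transitive on the parabolic $k$-subgroups opposite to $P_x$, so all of these belong to the family $(P_y)_{y\in X}$. Any $\GG(k)$-conjugate of $P$ is opposite to some $P_x$, because $\Gamma$ is dense. Hence the family consists of all $\GG(k)$-conjugates of $P$, and any two distinct conjugates are opposite.

Choose a maximal split $k$-torus and simple relative roots for which $P$ is standard. Let $\delta$ be a simple relative root occurring in $R$. The reflection $s_\delta$ moves $P$ to a different, and hence opposite, parabolic subgroup. So it makes all relative roots of $R$ negative, and all of them are multiples of $\delta$. This applies to the highest relative root, which involves every simple relative root. Therefore $\GG$ has $k$-rank $1$, and $x\mapsto P_x$ is an isomorphism of $\MM$ onto the Moufang set of $\GG$.
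\end{proof}

\section{Type $G_2$ in characteristic $3$}\label{sec:ree}

It remains to treat the case excluded in \S~\ref{sec:lie}. We use the roots $a,b$ and the isogeny $\pi$ of Definition~\ref{def:ree}, and write $G_\alpha$ for the root subgroup of $\alpha$.

\begin{theorem}\label{thm:ree}
If $G$ has type $G_2$ and $\Char K=3$, then $\MM$ is a Ree--Tits Moufang set.
\end{theorem}

\begin{lemma}\label{lem:field}
Let $E$ be an additive subgroup of a commutative $\FF_3$-algebra, with $1\in E$. Assume that each $0\neq z\in E$ is invertible and satisfies $z^2E=E$. Then $E$ is a subfield.
\end{lemma}
\begin{proof}
One has $z=z^2+1-(z+1)^2$ and $z^{-1}=z^{-2}z$.
\end{proof}

\begin{lemma}\label{lem:borel}
In the setting of Theorem~\ref{thm:ree}, $P$ is a Borel subgroup.
\end{lemma}
\begin{proof}
Suppose that $P$ is maximal. The isogeny $\pi$ is bijective on $K$-points and interchanges the two classes of maximal parabolic subgroups. Replacing $\Gamma$ by $\pi(\Gamma)$ if necessary, we may assume that the roots of $L$ are $\pm a$. Then $Z=G_{3a+2b}\cong K$, and $R/Z\cong K^4$ has coordinates indexed by $b$, $a+b$, $2a+b$, $3a+b$. The commutator is an alternating $K$-bilinear form on $R/Z$ with values in $Z$. In characteristic $3$ it has rank $2$, and its radical is the image of $G_{a+b}G_{2a+b}$.

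Since $U$ is dense in $R$, we have $[U,U]\neq 1$. So $S\neq 0$, and Theorem~\ref{thm:grading} applies. Identify $Z$ with $K$ linearly in such a way that $1\in S$. For $0\neq t\in S$ we have $\lambda(t)\in H$, whence $t^2S=S$. By Lemma~\ref{lem:field}, $S$ is a subfield $k$ of $K$, and $\lambda(k^\times)\subseteq H$.

The image $E$ of $U$ in $R/Z$ is thus a $k$-subspace that spans $K^4$, and the form takes values in $k$ on $E$. Choose $e_1,e_2\in E$ with non-zero pairing, and $e_3\in E$ outside $Ke_1+Ke_2$. Subtracting a $k$-linear combination of $e_1,e_2$ from $e_3$, we obtain a non-zero element of $E$ in the radical. Let $u_0\in U$ be a preimage. It lies in the commutative group $G_{a+b}G_{2a+b}Z$. Hence
\[
u=u_0\lambda(-1)u_0^{-1}\lambda(-1)^{-1}
\]
is a non-trivial element of $U\cap G_{a+b}G_{2a+b}$.

In characteristic $3$, conjugation by $x_a(c)$ sends $x_{a+b}(s)x_{2a+b}(t)$ to $x_{a+b}(s)x_{2a+b}(t\pm2cs)$. So $u$ is $L$-conjugate to a non-trivial element of $G_\alpha$, where $\alpha=a+b$ or $\alpha=2a+b$. Then $u\in P^-nP^-$ for a representative $n$ of the reflection $s_\alpha$. By Lemma~\ref{lem:mu}, $s_\alpha$ inverts $\ell$. This is impossible, since $s_\alpha$ fixes a root of level $1$, namely $3a+b$ or $b$.
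\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ree}]
By Lemma~\ref{lem:borel} we may assume that $P$ and $P^-$ are the Borel subgroups of Definition~\ref{def:ree}. Then $L=T$, and $N$ acts on $T$ by inversion. Put $\chi_1=2a+b$ and $\chi_2=3a+2b$. These characters form a basis of $X^*(T)$. In characteristic $3$ the centre of $R$ is $C=G_{\chi_1}G_{\chi_2}$. We identify $C$ with the ring $K\times K$ using $x_{\chi_1},x_{\chi_2}$, and $T$ with its group of units using $\chi_1,\chi_2$. Then $T$ acts on $C$ by multiplication.

\emph{The field.} Since $U$ is nilpotent and dense in $R$, the group $E=U\cap C$ is non-zero. No reflection is represented in $N$, so by Lemma~\ref{lem:mu}(1) both coordinates of any $0\neq z\in E$ are non-zero. After conjugating $\Gamma$ by an element of $T$, we may assume that $e=(1,1)\in E$. Let $\tau_z\in T$ be the element corresponding to $z$. By Lemma~\ref{lem:mu}(3) we have $\mu(z)=\tau_z\mu(e)\tau_z^{-1}=\tau_z^2\mu(e)$. Hence
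\begin{equation}\label{eq:tau}
\tau_z^2\in H\qquad\text{for all }0\neq z\in E.
\end{equation}
By Lemma~\ref{lem:field}, $E$ is a subfield of $K\times K$. Thus $E=\{(s,\theta(s))\mid s\in k\}$ for a subfield $k\subseteq K$ and a field embedding $\theta:k\to K$. Since $H$ preserves $E$, we have
\begin{equation}\label{eq:chi}
\chi_1(h)\in k,\qquad \chi_2(h)=\theta(\chi_1(h))\qquad\text{for all }h\in H.
\end{equation}
Enlarging $K$, we extend $\theta$ to an automorphism of $K$. It acts on $G$ through the $\FF_3$-structure and commutes with $\pi$.

\emph{A matrix coefficient.} Let $G\subseteq\GL(V)$ be the irreducible 7-dimensional representation, of highest weight $\chi_1$. Let $v$ be an $\FF_3$-rational highest weight vector, and let $v^*$ be the linear form with $v^*(v)=1$ that vanishes on the other weight spaces. Put $f(g)=v^*(gv)$. Then $f=\chi_1(t)$ on $R^-tR$ for $t\in T$, and $f=0$ on $NR$. The isogeny $\pi$ preserves $R$, $R^-$, $T$ and $N$, and $\chi_1\circ\pi=\chi_2$. So~\eqref{eq:bruhat} and~\eqref{eq:chi} give
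\begin{equation}\label{eq:f}
f(\gamma)\in k,\qquad f(\pi(\gamma))=\theta(f(\gamma))=f(\theta(\gamma))\qquad\text{for all }\gamma\in\Gamma.
\end{equation}

As $\Gamma$ is irreducible on $V$, there are bases $(\gamma_iv)$ of $V$ and $(v^*\circ\gamma_j')$ of $V^*$ with $\gamma_i,\gamma_j'\in\Gamma$. By~\eqref{eq:f}, every vector in $\Gamma v$ has coordinates in $k$ with respect to the first basis. So $\Gamma$ preserves a $k$-structure on $V$, and $\Gamma\subseteq\GG(k)$ for a $k$-form $\GG$ of $G$. The Borel subgroups $P,P^-$ are closures of subgroups of $\Gamma$, so they are defined over $k$ in $\GG$. A quasi-split group of type $G_2$ is split. Therefore $\GG(k)=\tau G(k)\tau^{-1}$ for some $\tau\in T$. Since $e\in\GG(k)$, both $\chi_i(\tau)$ lie in $k$, that is, $\tau\in G(k)$. We conclude that $\Gamma\subseteq G(k)$. In particular, $\theta(k)\subseteq k$.

The representations $\gamma\mapsto\pi(\gamma)$ and $\gamma\mapsto\theta(\gamma)$ of $\Gamma$ on $V$ are irreducible. In such a representation the annihilator of $v$ in the group algebra is determined by the matrix coefficient of $(v^*,v)$. By~\eqref{eq:f} they are therefore conjugate by an element of $\GL(V)$. By density, this element normalizes $G$, $R$ and $R^-$, so it acts on $G$ as an element of $T$. Since $\pi(e)=e=\theta(e)$, that element of $T$ is trivial. Hence
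\[
\pi(\gamma)=\theta(\gamma)\qquad\text{for all }\gamma\in\Gamma.
\]
For $\gamma=(s,\theta(s))\in E$ this says that $\theta^2(s)=s^3$. Thus $(k,\theta)$ is as in Definition~\ref{def:ree}, and $U\subseteq R^\theta$.

\emph{The root group.} Put $R_1=G_{a+b}G_{3a+b}C$. Each of the groups $R/R_1$, $R_1/C$, $C$ is a copy of $K\times K$ on which $\pi$ acts by $(s,t)\mapsto(t,s^3)$. So the first coordinate embeds each of the three corresponding subquotients of $R^\theta$ into $k$. To prove that $U=R^\theta$, it suffices to show that the three subquotients of $U$ map onto $k$. For $C$ this is known. The other two images are non-zero, since $U$ is dense in $R$ and $[R,R]\not\subseteq C$.

We have $a=2\chi_1-\chi_2$ and $a+b=\chi_2-\chi_1$. By~\eqref{eq:tau}, the two images are stable under multiplication by $(s^2/\theta(s))^2$ and by $(\theta(s)/s)^2$ respectively, for all $s\in k^\times$. Taking $s=r^2\theta(r)$ in the first case and $s=r\theta(r)$ in the second, we obtain the multipliers $r^2$ and $r^4$. So both images are modules over the subring $k_0\subseteq k$ generated by the fourth powers. This subring is a field, as $x^{-1}=x^3(x^{-1})^4$. It is infinite, because $\Gamma\subseteq G(k)$ is infinite. For $r\in k$ the polynomial $(r+c)^4=r^4+r^3c+rc^3+c^4$ in $c$ takes values in $k_0$ for all $c\in k_0$. Hence its coefficients lie in $k_0$, and $k_0=k$.

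This proves that $U=R^\theta$. Conjugation by $w$ gives $U^-=(R^-)^\theta$. Since $\Gamma=\langle U,U^-\rangle$, the map $x\mapsto P_x$ identifies $\MM$ with the Ree--Tits Moufang set of $(k,\theta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
We may replace $K$ by its algebraic closure. Then $\mathit{(1)\implies(2)}$ follows from Theorems~\ref{thm:embed}, \ref{thm:alg} and~\ref{thm:ree}. The root groups in (2) are subgroups of unipotent groups, which gives the converse. Over a field of characteristic $\neq 2,3$, the Moufang sets of absolutely simple groups of relative rank one are exactly those of finite-dimensional central structurable division algebras~\cite[Chapters 4 and 5]{BDS}. This is $\mathit{(2)\iff(3)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:special}]
We use two facts about special Moufang sets. First, every $u\in U$ with $u^2\neq 1$ is conjugate to $u^4$ under $H$~\cite[\S~4]{DS}. Second, either $U$ is an elementary abelian 2-group, or $U$ has no non-trivial proper $H$-invariant subgroup~\cite{SW}.

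Let $\Gamma\subseteq\GL_n(K)$ with $K$ algebraically closed. By the first fact, every eigenvalue $\varepsilon$ of an element of $U$ satisfies $\varepsilon^2=1$ or $\varepsilon^{4^{n!}}=\varepsilon$. So only finitely many characteristic polynomials occur on $\overline U$, and $\overline U{}^\circ$ is unipotent. As $U$ is infinite, $U\cap\overline U{}^\circ$ is a non-trivial nilpotent $H$-invariant subgroup. The second fact, applied to its centre, shows that $U$ is abelian.

If $\Char K\neq 2,3$, then $\MM$ comes from a structurable division algebra by Theorem~\ref{thm:1}. Commutators in its root group are given, up to a non-zero scalar, by $x\bar y-y\bar x$; see~\cite{BDS}. Taking $y=1$, we see that the involution is trivial. A structurable algebra with trivial involution is a Jordan algebra.
\end{proof}

\section{A proper Moufang set with free root groups}\label{sec:free}

Let $X=\{\infty,0\}\sqcup(\mathbb N\times\ZZ)$. Let $w$ be the permutation of $X$ that interchanges $\infty$ and $0$ and sends $(i,j)$ to $(i,j+1)$. By a \emph{pair} we mean a 2-element subset of $X$. The only pair stabilized by a non-trivial power of $w$ is $A_0=\{\infty,0\}$. We write $[A]$ for the $\langle w\rangle$-orbit of a pair $A$.

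To a sequence $f_1,f_2,\dots$ of injective partial maps from $X$ to $X$ we attach a graph. Its vertices are the orbits $[A]$. For each $i$ and each pair $A$ contained in the domain of $f_i$, it has one edge joining $[A]$ to $[f_iA]$. Loops and multiple edges count as cycles.

\begin{construction}\label{con:tree}
We start with empty maps $f_i$ and extend them step by step. At each stage only finitely many values are defined in total, and the graph has no cycles. There are three kinds of steps.

(a) Given $i$ and a point $x$ outside the domain of $f_i$, choose a point $x'$ in an infinite $\langle w\rangle$-orbit that contains neither $x$ nor any point of a domain or a range. Put $f_i(x)=x'$. The new edges join $[\{x,y\}]$ to $[\{x',f_iy\}]$, where $y$ runs over the old domain of $f_i$. The vertices $[\{x',f_iy\}]$ were isolated. They are pairwise distinct, and they differ from all the vertices $[\{x,y\}]$. So no cycle is created.

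(b) Given $i$ and a point outside the range of $f_i$, apply (a) to $f_i^{-1}$.

(c) Given a pair $A$ such that $[A]$ is not in the component of $[A_0]$, choose $i$ such that $f_i$ is still empty, and let $f_i$ map $A_0$ bijectively onto $A$. This adds one edge between two different components.

There are countably many requirements of these three kinds, and we meet them in turn, skipping those that are already satisfied. In the limit all $f_i$ are permutations of $X$, and the graph is a tree.
\end{construction}

Let $F$ be the free group on the symbols $w,f_1,f_2,\dots$, acting on $X$ by these permutations.

\begin{lemma}\label{lem:free}
The action of $F$ on $X$ is faithful and $2$-transitive. The subgroup fixing both $\infty$ and $0$ is $\langle w^2\rangle$.
\end{lemma}
\begin{proof}
Since the graph is connected, $F$ is transitive on pairs. Since $w$ interchanges $\infty$ and $0$, the action is 2-transitive.

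We claim that the stabilizer of $A_0$ is $\langle w\rangle$. Otherwise choose a reduced word $g\notin\langle w\rangle$ that stabilizes $A_0$ and has the smallest possible number $r\ge 1$ of letters $f_i^{\pm1}$. Applying the letters of $g$ to $A_0$ one after another, we obtain a closed path of length $r$ in the tree. This path traverses some edge and then immediately returns along it. So $g$ has a subword $f_i^{-\epsilon}w^mf_i^{\epsilon}$, where $\epsilon=\pm1$ and $w^m$ stabilizes the pair reached after the letter $f_i^\epsilon$. As $g$ is reduced, $m\neq 0$, and this pair is $A_0$. The part of $g$ applied up to that moment stabilizes $A_0$, and has at least one but fewer than $r$ letters $f_i^{\pm1}$. This is a contradiction.

It follows that the subgroup fixing $\infty$ and $0$ is $\langle w^2\rangle$. It contains the kernel of the action and acts faithfully, so the kernel is trivial.
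\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Let $F_\infty$ be the stabilizer of $\infty$ in $F$. Since $F$ is free, we can define an action of $F$ on $X\times\ZZ$ by
\[
f_i(x,m)=(f_ix,m),\qquad w(\infty,m)=(0,m+1),\qquad w(x,m)=(wx,m)\ \text{ for }x\neq\infty.
\]
It commutes with translations of $\ZZ$. Hence the formula $g(\infty,m)=(\infty,m+\nu(g))$ defines a homomorphism $\nu:F_\infty\to\ZZ$, and $\nu(w^2)=1$. Put $U=\ker\nu$. Then $F_\infty=U\rtimes\langle w^2\rangle$. By Lemma~\ref{lem:free}, $U$ acts simply transitively on $X\setminus\{\infty\}$. As $U$ is normal in $F_\infty$, the groups $U_{g\infty}=gUg^{-1}$, $g\in F$, are well defined and make $X$ a Moufang set.

The group $U$ and the little projective group $\Gamma$ are subgroups of $F$, so they are free. If $U$ were cyclic, the free group $F_\infty=U\rtimes\ZZ$ would be solvable and not cyclic, which is impossible. So $U$ and $\Gamma$ are non-abelian. An element of $\Gamma$ that interchanges $\infty$ and $0$ has infinite order, and its square fixes both points. Hence the Moufang set is proper. Finally, $\Gamma$ is a countable free group, so it embeds into $\SL_2(\ZZ)$.
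\end{proof}

\end{document}
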